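# Coxeter elements, self-maps and fixed points of homogeneous spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the endomorphisms of the rational cohomology ring of every complex flag manifold $U(n)/U(n_1)\times\cdots\times U(n_s)$, including all Grassmannians. We then prove the conjecture of Glover and Homer on the fixed point property of real, complex and quaternionic flag manifolds, and determine all the $1$-connected compact homogeneous spaces that have this property.

**Mathematics Subject Classification:** 55M20; 57T15; 14M15

**Key words:** Homogeneous spaces, Cohomology endomorphisms, Fixed point property, Schubert calculus

## 1 Introduction

All Lie groups below are compact, and $H^*(X)$ means rational cohomology unless other coefficients are shown. An element $x\in H^{2i}(X)$ is given the degree $|x|=i$. Ring homomorphisms preserve degrees, and one is called *trivial* if it vanishes in positive degrees. The endomorphism that multiplies degree $i$ by $\rho^i$ is written $\psi_\rho$. A space has the *fixed point property* if each of its continuous self-maps has a fixed point. The Lefschetz number of a self-map $f$ is $L(f)$.

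Borel [1] presented the cohomology of flag manifolds by generators and relations. Duan and Zhao [7] used an integral presentation, supplied by Schubert calculus, to construct the cohomology of Lie groups. Another basic use of such a presentation is to describe the self-maps of the space. To our knowledge, the following problem has remained open even for the complex Grassmannians.

**Problem 1.1.** *Classify the cohomology endomorphisms of the complex flag manifolds. Decide which $1$-connected homogeneous spaces have the fixed point property.*

We solve both parts. Call $X=G/H$ a *simple space* if $G$ is a connected simple Lie group and $H$ is a proper closed connected subgroup containing a maximal torus $T$. Let $W_H\subset W$ be the Weyl groups, and let $R$ be the ring of $W_H$-invariant polynomials on $\mathfrak t_{\mathbb C}$. Then

$$A:=H^*(X;\mathbb C)=R/\langle f_1,\dots,f_r\rangle,\tag{1.1}$$

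where the $f_i$ are basic invariants of $W$ with rational coefficients. Their degrees satisfy $|f_1|\le\cdots\le|f_{r-1}|<|f_r|=h$, the Coxeter number. In the construction of [7], the last relation produces the generator of $H^*(G)$ in dimension $2h-1$. Our starting point is to omit that relation:

$$\widetilde A:=R/\langle f_1,\dots,f_{r-1}\rangle,\qquad q:=f_r\in\widetilde A.\tag{1.2}$$

The points of $\operatorname{Spec}\widetilde A$ at which $q=1$ form a finite set $\Omega$, made of eigenvectors of Coxeter elements. This set controls homomorphisms in all Lie types.

**Theorem 1.2.** *Let $X,X'$ be simple spaces with Coxeter numbers $h,h'$, and let $\varphi:A'\to A$ be a homomorphism.*

*i) If $h'<h$, then $\varphi$ is trivial.*

*ii) If $h'=h$, then $\varphi$ lifts uniquely to $\widetilde A'\to\widetilde A$, and the lift sends $q'$ to $\lambda q$ for a number $\lambda=\lambda(\varphi)$. If $\lambda=0$, then $\varphi$ is trivial. If $\lambda=\rho^h\ne0$, then $\varphi=\psi_\rho\varphi_0$ with $\lambda(\varphi_0)=1$, and $\varphi_0$ is determined by the induced map $\widehat\varphi_0:\Omega\to\Omega'$.*

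*iii) If $X=X'$ and $\lambda(\varphi)=1$, the trace of $\varphi$ is the number of fixed points of $\widehat\varphi$.*

For $\mathbb K=\mathbb R,\mathbb C,\mathbb H$ and positive integers $n_1+\cdots+n_s=n$ with $s\ge2$, let $F_{\mathbb K}(n_1,\dots,n_s)$ be the manifold of ordered orthogonal decompositions of $\mathbb K^n$ into subspaces of these dimensions. Denote its tautological bundles by $\gamma_j$. A permutation $\sigma$ with $n_{\sigma(j)}=n_j$ acts on this manifold and on its cohomology.

**Theorem 1.3.** *The endomorphisms of $H^*(F_{\mathbb C}(n_1,\dots,n_s))$ are exactly the following:*

*i) the maps $\psi_\rho\sigma$ with $\rho\in\mathbb Q$;*

*ii) the maps $c(\gamma_j)\mapsto P_j(x)$, $1\le j\le s$. Here $x=c_1(\gamma_i)$ for an index $i$ with $n_i=1$, and the polynomials $P_j\in\mathbb Q[t]$ satisfy*

$$P_j(0)=1,\qquad \deg P_j=n_j,\qquad P_1\cdots P_s=1-\kappa t^n\quad(\kappa\ne0).$$

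In particular, an endomorphism of the cohomology of a complex Grassmannian that kills $c_1$ is trivial.

**Theorem 1.4.** *The manifold $F_{\mathbb K}(n_1,\dots,n_s)$ has the fixed point property if and only if the $n_j$ are distinct and, when $\mathbb K=\mathbb R$ or $\mathbb C$, at most one of them is odd.*

**Theorem 1.5.** *A $1$-connected homogeneous space of a compact Lie group has the fixed point property if and only if it is a product of spaces of the following kinds:*

*i) $F_{\mathbb C}(n_1,\dots,n_s)$, with the $n_j$ distinct and at most one of them odd;*

*ii) $F_{\mathbb H}(n_1,\dots,n_s)$, with the $n_j$ distinct;*

*iii) the eight exceptional symmetric spaces* G, FI, FII, EII, EIII, EVI, EVIII, EIX.

For the Grassmannians $F_{\mathbb C}(k,l)$, Theorem 1.3 was conjectured in the 1970s. O'Neill [17] and Glover and Homer [9] treated $k\le3$, and the range where $l$ is at least of the order of $2k^2$. Hoffman [12] classified the endomorphisms that do not kill $c_1$, and we use his theorem. The endomorphisms in ii) appear in [10], which treats $F_{\mathbb C}(1,k,l)$ for large $l$. The description of the automorphisms was conjectured, and proved in special cases, in [13]. For other spaces and related rigidity results see [6, 15, 18, 20]. Theorem 1.4 is the conjecture of Glover and Homer [11], who proved its necessity part and some cases of sufficiency.

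The reducedness of $\widetilde A$ goes back to Kostant [14]. Shiga and Tezuka [21] exploited it in their work on Halperin's conjecture. For a Grassmannian, $\widetilde A$ is the small quantum cohomology ring, whose spectrum is described in [19]. Theorem 1.3 requires one further step: we omit two relations, which leaves an irreducible normal surface, and differentiate on that surface.

Section 2 contains the results that do not depend on the Lie type. Theorem 1.3 is proved in Section 3, and Theorems 1.4 and 1.5 in Section 4. The data used for the exceptional spaces are collected in Section 5.

## 2 Preliminaries in graded rings

### 2.1 The Coxeter orbit

We use the following facts from [3, Ch. V, §6]. Split the simple reflections into two sets of commuting ones, and let $\tau_+,\tau_-$ be the products over these sets. The Coxeter element $\tau_+\tau_-$ has an eigenvector $v$, with eigenvalue $e^{2\pi i/h}$, on which no root vanishes. For degree reasons $f_i(v)=0$ for $i<r$. Hence $f_r(v)\neq0$, and we scale $v$ so that $f_r(v)=1$. Then

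$$\Omega=W_H\backslash Wv,\qquad |\Omega|=[W:W_H].$$

For $\xi\in\Omega$ define $\mathrm{ev}_\xi:\widetilde A\to\mathbb C[t]$ by $g\mapsto g(\xi)t^{|g|}$.

**Lemma 2.1.** *i) The ring $R$ is generated in degrees $<h$. The map $\widetilde A\to A$ is bijective in those degrees, and its kernel in degree $h$ is $\mathbb Cq$.*

*ii) The ring $\widetilde A$ is free over $\mathbb C[q]$, and $\widetilde A/\langle q-1\rangle$ is the ring of functions on $\Omega$.*

*iii) The maps $\mathrm{ev}_\xi$ are jointly injective. In particular $\widetilde A$ is reduced.*

**Proof.** Let $\Psi$ be an irreducible component of the root system of $H$. Its largest degree is one more than the $\Psi$-height of its highest root. This height is at most the height of the same root in $G$, which is at most $h-1$. Equality in both places would make $\Psi$ the whole root system of $G$. This proves the first assertion of i), and the second is immediate.

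The ring $R$ is free of rank $[W:W_H]$ over $\mathbb C[f_1,\dots,f_r]$. So $\widetilde A$ is free over $\mathbb C[q]$, and $\widetilde A/\langle q-1\rangle$ has dimension $|\Omega|$. This gives ii). A homogeneous element vanishing on $\Omega$ is therefore divisible by $q-1$, and must be zero. This gives iii). $\square$

**Proof of Theorem 1.2.** Suppose $h'\le h$. By Lemma 2.1 i), $\varphi$ lifts uniquely to $\Phi:R'\to\widetilde A$. The lift kills every basic invariant of $W'$ of degree $<h$, and sends one of degree $h$ to a multiple of $q$. If it kills all of them, it factors through the finite dimensional ring $A'$. It is then trivial, because $\widetilde A$ is reduced. This proves i), and the case $\lambda=0$ of ii).

If $\lambda=\rho^h\ne0$, the lift of $\varphi_0=\psi_\rho^{-1}\varphi$ sends $q'$ to $q$. It thus induces a map $\Omega\to\Omega'$, which determines it by Lemma 2.1 iii).

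In iii), $\Phi$ is a graded endomorphism of a free $\mathbb C[q]$-module, so its trace is a constant. Evaluate this constant at $q=0$ and at $q=1$. $\square$

**Corollary 2.2.** *Let $f$ be a self-map of a simple space with $L(f)=0$. Then $\lambda(f^*)=\pm1$, and the nonzero eigenvalues of $f^*$ are roots of unity.*

**Proof.** Since $f^*$ is nontrivial, $f^*=\psi_\rho\varphi_0$ with $\rho^h=\lambda\in\mathbb Q^\times$. The powers of $\varphi_0$ are nontrivial and finite in number. Hence the nonzero eigenvalues of $\varphi_0$ are roots of unity, and at least one occurs in positive degree. The eigenvalues of $f^*$ are algebraic integers, so $\rho$ is one too. Now $0=L(f)=1+\rho z$ with $z$ an algebraic integer. Therefore $\rho$ is a unit and $\lambda=\pm1$. $\square$

**Lemma 2.3.** *Let $D$ be a graded normal domain over $\mathbb C$, and let $\Phi:\widetilde A\to D$ be a homomorphism with $\Phi(q)\neq0$. There are a point $\xi\in\Omega$ and an element $y\in D$ such that*

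$$y^{h/d}=\Phi(q),\qquad \Phi(g)=g(\xi)\,y^{|g|/d}\quad\text{for homogeneous }g.$$

*Here $d=|y|$ is the greatest common divisor of the degrees $|g|$ with $g(\xi)\ne0$, and the right side means $0$ when $g(\xi)=0$. The number $d$ is a proper divisor of $h$.*

**Proof.** The prime ideal $\ker\Phi$ contains some $\ker\mathrm{ev}_\xi$, by Lemma 2.1 iii). Every nonzero homogeneous ideal of the image of $\mathrm{ev}_\xi$ contains a power of $\mathrm{ev}_\xi(q)=t^h$. So the two kernels are equal.

Thus $\Phi(\widetilde A)$ is identified with a subring of $\mathbb C[t]$ whose fraction field is $\mathbb C(t^d)$. Let $y\in\operatorname{Frac}D$ correspond to $t^d$. Then $y^{h/d}=\Phi(q)$, and $y\in D$ by normality. Finally $d<h$ by Lemma 2.1 i). $\square$

### 2.2 Products of simple spaces

**Theorem 2.4.** *Let $f$ be a self-map of a product $X=X_1\times\cdots\times X_N$ of simple spaces. Then $L(f)$ is a (possibly empty) product of Lefschetz numbers of self-maps of the $X_i$.*

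**Proof.** We use complex coefficients. Write $X=Y\times Z$, where $Y$ collects the factors with the largest Coxeter number $h$. The tensor product of the rings $\widetilde A_i$ of these factors is reduced, and agrees with $H^*(Y)$ in degrees $<h$. As in Theorem 1.2 i), every homomorphism $H^*(Z)\to H^*(Y)$ is trivial. So $f^*$ preserves the ideal $J$ generated by $H^{>0}(Z)$.

Filter $H^*(X)$ by the powers of $J$, and filter each quotient by the powers of the augmentation ideal. The associated graded ring is $\operatorname{gr}H^*(Y)\otimes\operatorname{gr}H^*(Z)$. On it $f^*$ acts as $\operatorname{gr}f_Y^*\otimes\operatorname{gr}f_Z^*$, where $f_Y,f_Z$ are obtained from $f$ by inclusion and projection. Hence $L(f)=L(f_Y)L(f_Z)$. By induction we may assume that all factors have Coxeter number $h$.

Then $f^*$ lifts to homomorphisms $\Phi_i:\widetilde A_i\to\bigotimes_j\widetilde A_j$ with $\Phi_i(q_i)=\sum_jM_{ij}q_j$. If this sum is zero, $\Phi_i$ is trivial. Otherwise compose $\Phi_i$ with any of the jointly injective maps

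$$\textstyle\bigotimes_j\mathrm{ev}_{\xi_j}:\bigotimes_j\widetilde A_j\to\mathbb C[t_1,\dots,t_N].$$

By Lemma 2.3, $\sum_jM_{ij}t_j^h$ is a proper power $y^{h/d}$. Since $\alpha t_j^h+\beta t_k^h$ is square free when $\alpha\beta\neq0$, the sum has a single term, say with $j=\pi(i)$. Then $y$ is a multiple of $t_j^d$. This holds for all choices of the points $\xi_j$, so the image of $\Phi_i$ lies in $\widetilde A_{\pi(i)}$.

Thus $f^*$ is either trivial on $A_i$, or sends it into $A_{\pi(i)}$ by the homomorphism induced by $X_{\pi(i)}\subset X\to X\to X_i$. A high power of $f^*$ has image in the tensor product of those $A_i$ for which $i$ is periodic under $\pi$. The trace of $f^*$ may be computed on that subring. It is the product, over the cycles of $\pi$, of the traces of the composites around the cycles. $\square$

### 2.3 Two results on complete intersections

**Lemma 2.5.** *Let $m_1,\dots,m_N$ be positive integers, let $\epsilon\in\{1,2\}$, and let $1\le j\le N-2$. Then*

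$$\mathbb C[x_1,\dots,x_N]\Big/\Big\langle \sum_i m_ix_i^{\epsilon k}\Big\rangle_{1\le k\le j}$$

*is a normal domain of dimension $N-j$.*

**Proof.** At a nonzero solution of the equations, the numbers $x_i^\epsilon$ take more than $j$ distinct nonzero values. This follows from the Vandermonde determinant and the positivity of the $m_i$. The Jacobian matrix therefore has rank $j$ there. So the ring is a complete intersection of dimension $N-j\ge2$, regular away from the origin. It is normal by Serre's criterion, and its spectrum is a cone, hence connected. $\square$

**Lemma 2.6.** *Let $X$ be a simple space with odd Euler characteristic. If $H^*(X)$ has a system of generators of distinct degrees, then $L(f)$ is odd for every self-map $f$.*

**Proof.** The indecomposables have dimension at most one in each degree. So the eigenvalues of $f^*$ on them, and hence on $H^*(X)$, are integers. Write $H^*(X)=B\oplus J$, where $B$ and $J$ are the sums of the generalized eigenspaces with odd and even eigenvalues. Then $B$ is a subring, $J$ is an ideal, and $L(f)\equiv\dim B\pmod 2$.

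Choose a minimal presentation $H^*(X)=\mathbb Q[y_1,\dots,y_m,z_1,\dots,z_k]/I$ in which the $y_i$ generate $B$ and the $z_i$ lie in $J$. As $H^*(X)$ is a complete intersection, $I$ has $m+k$ minimal generators. The substitution $z=0$ retracts $I$ onto $I_B=I\cap\mathbb Q[y]$. So a minimal system of generators of $I_B$ extends to one of $I$.

The ring $B$ is finite dimensional, so $I_B$ needs at least $m$ generators. The remaining generators define the finite dimensional ring $C=H^*(X)/\langle y\rangle$, so there are at least $k$ of them. Both bounds are therefore equalities. Bézout's formula gives $\chi(X)=\dim B\cdot\dim C$, and $\dim B$ is odd. $\square$

## 3 The endomorphisms of $H^*(F_{\mathbb C}(n_1,\dots,n_s))$

Let $X=F_{\mathbb C}(n_1,\dots,n_s)$, so that $h=n$. Theorem 1.3 is clear for projective spaces. We therefore assume that $n_j\le n-2$ for all $j$.

### 3.1 Lifting to a surface

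Let $x_1,\dots,x_n$ be the Chern roots. Divide the indices into blocks $I_j$ of size $n_j$, so that $c(\gamma_j)=\prod_{i\in I_j}(1+x_i)$. With $e_i$ the elementary symmetric polynomials, put

$$O_p=\mathbb C[x_1,\dots,x_n]/\langle e_1,\dots,e_{n-p}\rangle,\qquad B=O_2^{W_H}.$$

The ring $O_p$ agrees with $H^*(U(n)/T;\mathbb C)$ in degrees $\le n-p$. By Lemma 2.5, $O_2$ and $B$ are normal domains of dimension $2$. In $O_2[t]$ we have

$$\prod_i(t-x_i)=t^n+at+b.\tag{3.1}$$

Thus $\widetilde A=B/\langle a\rangle$ with $q=-b$, and $A=B/\langle a,b\rangle$. A point of $\Omega$ is an ordered partition of the group $\mu_n$ of $n$-th roots of unity into blocks of sizes $n_1,\dots,n_s$.

Fix a nontrivial endomorphism $\varphi$ of $H^*(X)$. The generators and the relations of $B$ have degrees $\le n-2$. Hence $\varphi$ lifts uniquely to an endomorphism $\Phi$ of $B$, defined over $\mathbb Q$. Since $\lambda=\lambda(\varphi)\ne0$, we may write

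$$\Phi(a)=\lambda'a,\qquad \Phi(b)=\lambda(b+\ell a),\tag{3.2}$$

with $\lambda'\in\mathbb Q$ and $\ell\in H^2(X)$.

**Lemma 3.1.** *If $\lambda'\neq0$, then $\varphi$ is an automorphism. If $\lambda'=0$, there are a point $\xi\in\Omega$, a common divisor $d$ of the $n_j$, and an element $y\in B$ of degree $d$, such that*

$$y^m=-\lambda(b+\ell a),\qquad \Phi(g)=g(\xi)\,y^{|g|/d},\qquad m=n/d.\tag{3.3}$$

**Proof.** If $\lambda'\ne0$, the elements $\Phi(a),\Phi(b)$ generate $\langle a,b\rangle$. They form a system of parameters, so $\Phi(B)$ has dimension $2$. As $B$ is a domain of dimension $2$, $\Phi$ is injective. It is then bijective in each degree.

If $\lambda'=0$, then $\Phi$ factors through $\widetilde A$, and Lemma 2.3 applies. The number $d$ divides $n_j$ because $c_{n_j}(\gamma_j)$ does not vanish at $\xi$. $\square$

### 3.2 The automorphisms

We use the degree formula of Borel and Hirzebruch [2]:

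$$\int_X\Big(\sum_jt_j\,c_1(\gamma_j)\Big)^{\dim_{\mathbb C}X}=C\prod_{i<j}(t_i-t_j)^{n_in_j},\qquad C\ne0.\tag{3.4}$$

**Lemma 3.2.** *Every automorphism $\varphi$ has the form $\psi_\rho\sigma$.*

**Proof.** For $s=2$ this is contained in Hoffman's theorem [12]: an endomorphism of the rational cohomology of a complex Grassmannian which is nonzero on $H^2$ has that form. Let $s\ge3$.

By (3.4), $\varphi$ permutes the hyperplanes $t_i=t_j$ of $H^2(X)$ and preserves their multiplicities. The lines that lie on the greatest number of these hyperplanes are those spanned by the $c_1(\gamma_j)$. The only linear relation among these classes is that their sum is zero. Hence $\varphi(c_1(\gamma_j))=\rho\,c_1(\gamma_{\sigma(j)})$ for one scalar $\rho$ and a permutation $\sigma$. The equalities $n_in_j=n_{\sigma(i)}n_{\sigma(j)}$ give $n_{\sigma(j)}=n_j$, since $s\geq3$. So we may assume that $\varphi$ is the identity on $H^2(X)$.

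Write $\varphi=\psi_\rho\varphi_0$ as in Theorem 1.2. Since $\varphi_0$ has finite order, $|\rho|=1$. Choose $\xi\in\Omega$ whose blocks are *arcs*, that is, sets of consecutive roots of unity. The sum over the $j$-th block of $\xi$ is $\rho$ times the sum over the $j$-th block of $\widehat\varphi_0(\xi)$.

Among the subsets of $\mu_n$ of a given size, the arcs are exactly those whose sum has the largest modulus. So the blocks of $\widehat\varphi_0(\xi)$ are arcs as well. A geometric progression with ratio $e^{2\pi i/n}$ and given length $<n$ is determined by its sum. It follows that $\rho\,\widehat\varphi_0(\xi)=\xi$. Thus $\Phi$ fixes the point $\xi$ of $\operatorname{Spec}B$.

The entries of $\xi$ are distinct, so $a,b$ are local coordinates at $\xi$. Differentiating (3.1) there gives $dx_i=-(\xi_i^2\,da+\xi_i\,db)/n$. If $w_j$ is the midpoint of the $j$-th arc on the unit circle, then $dc_1(\gamma_j)$ is a nonzero multiple of

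$$w_j\,\frac{\cos(n_j\pi/n)}{\cos(\pi/n)}\,da+db.$$

At least two blocks have $n_j<n/2$, and their midpoints differ. So two of the $\Phi$-invariant functions $c_1(\gamma_j)$ are local coordinates at $\xi$. Hence $\Phi$ is the identity on the completed local ring at $\xi$, into which the domain $B$ embeds. $\square$

### 3.3 The equation $y^m=-\lambda(b+\ell a)$

**Lemma 3.3.** *In (3.3) one has $d=1$.*

**Proof.** Suppose $d\ge2$, so that $n\geq4$. Call a point of $\Omega$ *symmetric* if each of its blocks is a union of cosets of $\mu_d$. Such points exist, and $\ell$ vanishes at all of them.

Fix a block $I_j$, and let $S$ be its complement. In degrees $\le n-2$ we have $c(\gamma_j)=\prod_{i\in S}(1+x_i)^{-1}$. So $y$ is a polynomial in the $x_i$ with $i\in S$, and $\ell=\sum_{i\in S}\nu_ix_i$ with $\nu_i\in\mathbb Q$. With all indices running through $S$, put

$$z_i=(n-1)x_i-n\ell,\qquad N=\prod_iz_i+\sum_i\nu_ix_i\prod_{k\ne i}z_k .$$

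Substituting $(n-1)x_i=z_i+n\ell$ gives

$$(n-1)N=\Big(n-1+\sum_i\nu_i\Big)\prod_iz_i+n\ell\,N',\qquad N'=\sum_i\nu_i\prod_{k\ne i}z_k.\tag{3.5}$$

*Step 1: $y^{m-1}$ divides $N$ in $O_2$.* Extend the derivation $\partial=\partial/\partial b$ of $\mathbb C(a,b)$ to the fraction field of $O_2$. Put $u=b+\ell a$. From $x_i^n+ax_i+b=0$ we get

$$\partial x_i=\frac{x_i}{(n-1)ax_i+nb}=\frac{x_i}{az_i+nu}.$$

Let $\Pi=\prod_{i\in S}(az_i+nu)$. Then $\Pi\,\partial y\in O_2$, so $y^{m-1}$ divides $\Pi\,\partial u$ by (3.3). On the other hand $\partial u=1+a\sum\nu_i\partial x_i$, whence

$$\Pi\,\partial u\equiv a^{|S|}N\pmod u .$$

Therefore $y^{m-1}$ divides $a^{|S|}N$. The origin is the only common zero of $y$ and $a$, and $O_2$ is normal of dimension $2$. The claim follows.

*Step 2: $N\ne0$.* Suppose $N=0$. Evaluating (3.5) at a symmetric point gives $\sum\nu_i=1-n$. In particular $\ell\ne0$, and so $N'=0$ in $O_2$. Since $|N'|=|S|-1\le n-3$, we also have $N'=0$ in $O_3$.

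The coefficients of each linear form $z_i$ add up to $n^2-1$. The $x_k$ with $k\in S$ are linearly independent in $O_3$. Hence $z_i$ is nonzero, and is not a multiple of any $x_i-x_k$ with $k\in S$.

Choose $i$ with $\nu_i\neq0$, and a height one prime $\mathfrak p$ of $O_3$ containing $z_i$. As $N'=0$, the ideal $\mathfrak p$ contains some $z_k$ with $k\ne i$, and so contains $x_i-x_k$. But $x_i-x_k$ is a prime element of $O_3$, by Lemma 2.5 with weights $(2,1,\dots,1)$. So $\mathfrak p=\langle x_i-x_k\rangle$, and $z_i$ is a multiple of $x_i-x_k$. This is a contradiction.

*Step 3: $X=F_{\mathbb C}(d,d)$.* Steps 1 and 2 give $n-n_j\ge n-d$. Hence every $n_j$ equals $d$, and $N$ is a nonzero scalar multiple of $y^{m-1}$.

On the symmetric points, $N$ is a constant times $\prod_{i\in S}x_i$, while $y^m$ and $x_1\cdots x_n$ are nonzero constants. So on these points $y$ is a nonzero constant times $c_d(\gamma_j)$. This holds for every $j$, and therefore $c_d(\gamma_1)/c_d(\gamma_2)$ is constant on the symmetric points. That ratio takes all the values in $\mu_m\setminus\{1\}$. Thus $m=2$.

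*Step 4: the remaining Grassmannian.* Now $S=\{1,\dots,d\}$ and all $\nu_i$ equal one number $\nu$. The rational class $N$ is proportional to $y$, so $N^2=0$ in $H^*(X)$. We have $\nu\ne0$, since otherwise $N$ would be a nonzero multiple of $x_1\cdots x_d$, whose square is not zero.

Restrict to the Grassmannian of $2$-planes in $\mathbb C^{d+2}$, which amounts to setting $x_3=\cdots=x_d=0$. Its Schubert classes $\sigma_{d-i,i}$ of middle degree $d$ are self-dual, so its intersection form is positive definite. Hence $N$ restricts to zero. This Grassmannian has no relations in degree $d$, so

$$(-n\ell)^{d-2}\,(z_1z_2+\nu x_1z_2+\nu x_2z_1)=0\quad\text{in }\mathbb Q[x_1,x_2],\qquad \ell=\nu(x_1+x_2).$$

The second factor must vanish. At $(x_1,x_2)=(1,0)$ this gives $\nu=1$. At $(1,-1)$ it gives $\nu=(1-n)/2$. This contradiction proves the lemma. $\square$

### 3.4 The proof of Theorem 1.3

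The maps in ii) are well defined, because $x^n=0$ and the relations of $H^*(X)$ are given by $\prod c(\gamma_j)=1$. Conversely, by Lemmas 3.1–3.3 it remains to consider (3.3) with $d=1$. We show that $y$ is proportional to a Chern root. This fact about linear forms with $y^n=0$ is classical (compare [13]), and we include a proof.

Complex conjugation of coefficients fixes $y^n$, so it multiplies $y$ by a scalar. After rescaling, $y=\sum\beta_ix_i$ with real $\beta_i$. If $n=3$, then $y^3=0$ and (3.4) show that two of the $\beta_i$ agree.

Let $n\ge4$. By (3.3), $|y(\eta)|$ has the same value for all orderings $\eta$ of $\mu_n$. Suppose $\beta_i\neq\beta_j$. Comparing $\eta$ with the ordering in which $\eta_i$ and $\eta_j$ are exchanged, we find that

$$\sum_{k\ne i,j}\beta_k\eta_k\ \text{ is perpendicular to }\ \eta_i-\eta_j .$$

Suppose also $\beta_k\ne\beta_l$ for a pair disjoint from $\{i,j\}$. Exchanging $\eta_k$ and $\eta_l$ shows that $\eta_k-\eta_l$ is perpendicular to $\eta_i-\eta_j$ for every $\eta$. This is false, since a regular $n$-gon has two parallel chords. So no two such pairs exist, and all the $\beta_i$ but one are equal.

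In both cases $y$ is a multiple of a single $x_i$. As $y$ is $W_H$-invariant, $\{i\}$ is a block. By (3.3), for some $\beta\neq0$,

$$\varphi(c(\gamma_j))=P_j(x_i),\qquad P_j(t)=\prod_{k\in I_j}(1+\beta\xi_kt).$$

These polynomials are rational because $\varphi$ is, and their product is $1-(-\beta t)^n$. $\square$

**Remark 3.4.** Theorem 1.3 fails with complex coefficients. On $F_{\mathbb C}(2,2)$ the class $y=\sigma_2+\sqrt{-1}\,\sigma_{1,1}$ has square zero, so $c(\gamma_1)\mapsto1+y$, $c(\gamma_2)\mapsto1-y$ is an endomorphism. Other Lie types have further endomorphisms even over $\mathbb Q$, such as $c\mapsto1+c_n$ on $Sp(n)/U(n)$ for odd $n$. We do not classify those, and Theorem 1.5 does not require it.

## 4 The fixed point property

We begin with three necessary conditions. The *degrees* of a connected group are those of the basic invariants of its Weyl group, each central circle contributing a $1$.

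**Lemma 4.1.** *Let $G$ be connected, and suppose that $G/H$ has the fixed point property. Then*

*i) $H$ has maximal rank;*

*ii) $H$ is its own normalizer;*

*iii) if $G/H$ is a simple space, $G$ and $H$ have the same number of even degrees.*

**Proof.** If i) fails, a topological generator of $T$ acts without fixed points. If $k\notin H$ normalizes $H$, the map $gH\mapsto gkH$ has no fixed point.

For iii), take an automorphism of $G$ that inverts $T$. It preserves $H$ and induces $\psi_{-1}$ on $H^*(G/H)$. Its Lefschetz number is the value at $t=-1$ of

$$\prod(1-t^{d_i})\Big/\prod(1-t^{d_i'}),$$

where the $d_i$ and $d_i'$ are the degrees of $G$ and $H$. This value is zero if iii) fails. By Wecken's theorem [5, Ch. VIII], a self-map with Lefschetz number zero of a closed $1$-connected manifold of dimension $\ge3$ is homotopic to a map without fixed points. The remaining space $S^2$ is excluded by ii). $\square$

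### 4.1 The classical flag manifolds (the proof of Theorem 1.4)

Necessity follows from Lemma 4.1. Part ii) forces the $n_j$ to be distinct. The parity condition comes from i) when $\mathbb K=\mathbb R$, and from iii) when $\mathbb K=\mathbb C$.

Assume now that $X$ satisfies the conditions of the theorem. We show that $L(f)\neq0$ for every self-map $f$.

**The complex case.** By Theorem 1.3, either $f^*=\psi_\rho$, or $f^*$ is of type ii) with $f^*x=\rho x$. The rational eigenvalue $\rho$ is an integer. Accordingly

$$L(f)=\sum_i\dim H^{2i}(X)\,\rho^i\qquad\text{or}\qquad L(f)=1+\rho+\cdots+\rho^{n-1}.\tag{4.1}$$

Both polynomials have nonnegative coefficients and constant term $1$, so their only possible integer root is $-1$. The first does not vanish at $-1$, because $\sum[n_j/2]=[n/2]$. In the second case the unique odd $n_j$ is $1$, so $n$ is odd and the value at $-1$ is $1$.

**The quaternionic and real cases.** Put $m_j=n_j$ if $\mathbb K=\mathbb H$, and $m_j=[n_j/2]$ if $\mathbb K=\mathbb R$. Let $M=\sum m_j$. By Borel's description [1], $H^*(X;\mathbb Z_{(3)})$ is the cohomology of $F_{\mathbb C}(m_1,\dots,m_s)$ with degrees doubled and zero blocks omitted. The Chern roots are replaced by the Pontryagin roots $z_i=x_i^2$.

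If only one $m_j$ is nonzero, $X$ is rationally acyclic and $L(f)=1$. Otherwise $M\ge3$, except when $X=F_{\mathbb R}(2,3)$. In that case a lift of $f$ to the double cover multiplies the Euler class $e$ of the plane bundle by a rational number $k$. As $p_1=e^2$ spans $H^{>0}(X)$, we get $L(f)=1+k^2$. So assume $M\geq3$.

First we exclude $f^*=\psi_\rho\sigma$ with $\rho\neq0$ and $\sigma\ne1$. This could only occur for $\mathbb K=\mathbb R$, with $\sigma$ exchanging blocks for which $n_i=2m$ and $n_j=2m+1$. Lift $f$ to the universal cover $SO(2M+1)/\prod SO(n_k)$, and let $y$ be the image of the Euler class of $\gamma_i$. Then

$$y^2=\rho^m\,p_m(\gamma_j)=\rho^m\prod_{k\in I_j}x_k^2 .$$

This identity has degree $2m$, so it holds in $\mathbb C[x_1,\dots,x_M]/\langle\sum x_i^{2k}\rangle_{k\le m}$. Since $m\le M-2$, that ring is a domain by Lemma 2.5. Hence $y$ is a nonzero multiple of $\prod_{k\in I_j}x_k$. This is impossible, because $y$ is invariant under the Weyl group of $SO(2m+1)$.

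Thus $L(f)$ is again given by one of the polynomials (4.1), formed with the $m_j$. It remains to exclude $\rho=-1$. As in [11], we use the operation $\mathcal P^1$ modulo $3$. Let $I$ be a nonempty block, chosen in case ii) to be the block of the distinguished generator. If $\rho=-1$, then $f^*$ negates $w=\sum_{i\in I}z_i$ and fixes $\mathcal P^1w=2\sum_{i\in I}z_i^2$. Naturality forces $\sum_{i\in I}z_i^2\equiv0\pmod 3$.

Now set all the $z_i$ equal to zero except three, of which at least one lies in $I$ and at least one outside $I$. The sum becomes $\pm z_k^2$ in $H^*(F_{\mathbb C}(1,1,1);\mathbb F_3)$, which is nonzero. This contradiction completes the proof. $\square$

### 4.2 The exceptional symmetric spaces

**Lemma 4.2.** *Every self-map of* G, FII, EIII *or* EVIII *has odd Lefschetz number.*

**Proof.** We apply Lemma 2.6. By Table 5.1 the Euler characteristics are odd, and the generators of $R$ have distinct degrees, with two exceptions. For G, the quadratic invariant of $W$ eliminates one of the two generators of degree $2$. For EVIII, the sum of the eighth powers of the roots of $E_8$ contains the monomial $x_1\cdots x_8$. So it eliminates the Euler class, which is one of the two generators of degree $8$. $\square$

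**Lemma 4.3.** *Every self-map of* FI, EII, EVI *or* EIX *has nonzero Lefschetz number.*

**Proof.** Let $\theta$ be the highest root, scaled so that $(\theta,\theta)=2$. It is the fundamental weight of an end node joined to its neighbour by a simple edge. The roots of $H$ are $\pm\theta$ and those orthogonal to $\theta$. Write $\dim X=4k$.

The group $H^4(X)$ is spanned by $u=\theta^2$. The flag manifold associated with $\theta$ has complex dimension $2k+1$, so $\theta^{2k+1}\ne0$ and hence $u^k\ne0$. The points of $\Omega$ correspond to the pairs $\pm\beta$ of long roots, and $u$ takes the value $\beta(v)^2\ne0$ at $\pm\beta$.

Suppose that $L(f)=0$, and write $f^*=\psi_\rho\varphi_0$. Since $u$ has no zero on $\Omega$, we have $\varphi_0(u)\ne0$. Corollary 2.2 gives $f^*u=\pm u$. So $f$ has degree $\pm1$, and is a homotopy equivalence of the $1$-connected manifold $X$.

*The sign is $+$.* The pullback of $p_1(X)$ to $G/T$ is $\sum\beta^2$, summed over the $2k$ roots with $(\beta,\theta)=1$. Write $\beta=\theta/2+\beta'$. The $\beta'$ add up to zero. The quadratic form $\sum\beta'^2$ is a multiple of the standard form $Q'$ on $\theta^\perp$, because $W_H$ acts irreducibly there. In cohomology $Q'=-\theta^2/2$. So the pullback of $p_1(X)$ equals $\kappa\theta^2$, where

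$$\kappa=\frac k2-\frac{\sum(\beta',\beta')}{2(r-1)}.\tag{4.2}$$

By Table 5.2, $\kappa$ is prime to $3$. By Chevalley's formula, $\theta^2$ is a single Schubert class of the torsion free ring $H^*(G/T;\mathbb Z)$. By Wu's theorem [16, §19], a homotopy equivalence preserves $p_1$ modulo $3$. Therefore $f^*u=u$.

*A fixed point in $\Omega$.* Let $P$ be the plane spanned by the real and imaginary parts of $v$. The map $\beta\mapsto\beta(v)$ is the orthogonal projection to $P$, followed by a similarity. The group $\langle\tau_+,\tau_-\rangle$ acts on $P$ as the dihedral group of order $2h$. It has a fundamental sector whose interior consists of regular dominant vectors [3, Ch. V, §6].

Let $\beta$ be a long root whose projection $z$ has maximal length. After applying the dihedral group, $z$ is dominant. Then $(\theta,z)\ge(\beta,z)=(z,z)$, so $\theta$ also projects to $z$. Pairing with a regular dominant vector of $P$ gives $\beta=\theta$. Moreover, one of $\tau_\pm$ fixes the fundamental weight $\theta$. Consequently the values of $u$ of largest modulus form one coset of $\mu_{h/2}$, and each is taken at just one point of $\Omega$.

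The permutation $\widehat\varphi_0$ multiplies $u$ by $\rho^{-2}$. Hence $\rho^2\in\mu_{h/2}$, that is, $\lambda(f^*)=1$. We may therefore take $\rho=1$. Then $\widehat\varphi_0$ preserves $u$, and fixes every point at which $|u|$ is largest. By Theorem 1.2 iii), $L(f)>0$, a contradiction. $\square$

### 4.3 The general case (the proof of Theorem 1.5)

By Sections 4.1 and 4.2, every self-map of a space in the list has nonzero Lefschetz number. By Theorem 2.4 the same holds for products of these spaces. The Lefschetz theorem gives sufficiency.

Conversely, let $X=G/H$ be $1$-connected with the fixed point property. We may take $G$ connected, and then $H$ is connected. It has maximal rank by Lemma 4.1. So $X$ is a product of simple spaces [4], and each factor, being a retract, has the fixed point property. We may thus assume that $X$ is simple. We apply conditions ii) and iii) of Lemma 4.1 to the known lists of subgroups of maximal rank [4, 8].

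For $G=SU(n)$ these conditions give the spaces in i).

For $G=Sp(n)$, the group $H$ is a product of unitary and symplectic groups. Condition iii) excludes unitary factors, and condition ii) then gives the spaces in ii).

For $G=SO(n)$ with $n\ge7$, the group $H$ is a product of unitary and special orthogonal groups. We count $SO(1)$ and $SO(2)$ among the latter. Two orthogonal factors would violate ii), since

$$S(O(k)\times O(l))\ \text{ normalizes and properly contains }\ SO(k)\times SO(l).\tag{4.3}$$

So $H$ has a factor $U(k)$ with $k\geq2$. The group $G$ has one odd degree if $n\equiv2\pmod4$, and none otherwise. Condition iii) therefore leaves only $H=U(2)\times SO(n-4)$ with $n\equiv2\pmod 4$. But this group has two odd degrees. Hence no space occurs.

For the exceptional groups, Table 5.3 lists the subgroups that satisfy iii). Each subgroup in its last column arises by splitting the orthogonal factor of $B_4$, $D_5T^1$, $D_6A_1$ or $D_8$ into smaller orthogonal groups. It violates ii) by (4.3). The eight subgroups that remain give the spaces in iii). $\square$

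## 5 The data of the exceptional spaces

Subgroups are denoted by their local types, with $T^i$ a central torus of dimension $i$.

**Table 5.1.** The spaces of Lemma 4.2.

| $X$ | $G$ | $H$ | degrees of $H$ | $\chi(X)$ |
|---|---|---|---|---|
| G | $G_2$ | $A_1^2$ | $2,2$ | $3$ |
| FII | $F_4$ | $B_4$ | $2,4,6,8$ | $3$ |
| EIII | $E_6$ | $D_5T^1$ | $1,2,4,5,6,8$ | $27$ |
| EVIII | $E_8$ | $D_8$ | $2,4,6,8,8,10,12,14$ | $135$ |

**Table 5.2.** The spaces of Lemma 4.3. In (4.2), $(\beta',\beta')$ is $3/2$ for a long root. It is $1/2$ for the six short roots that occur for $F_4$.

| $X$ | $G$ | $H$ | $k$ | $\sum(\beta',\beta')$ | $\kappa$ |
|---|---|---|---|---|---|
| FI | $F_4$ | $C_3A_1$ | $7$ | $15$ | $1$ |
| EII | $E_6$ | $A_5A_1$ | $10$ | $30$ | $2$ |
| EVI | $E_7$ | $D_6A_1$ | $16$ | $48$ | $4$ |
| EIX | $E_8$ | $E_7A_1$ | $28$ | $84$ | $8$ |

**Table 5.3.** The proper connected subgroups of maximal rank with as many even degrees as $G$.

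| $G$ | retained | excluded by (4.3) |
|---|---|---|
| $G_2$ | $A_1^2$ | none |
| $F_4$ | $B_4,\ C_3A_1$ | $D_4,\ B_2A_1^2,\ A_1^4$ |
| $E_6$ | $D_5T^1,\ A_5A_1$ | $D_4T^2,\ A_3A_1^2T^1,\ A_1^4T^2$ |
| $E_7$ | $D_6A_1$ | $D_4A_1^3,\ A_1^7$ |
| $E_8$ | $D_8,\ E_7A_1$ | $D_6A_1^2,\ D_4^2,\ D_4A_1^4,\ A_1^8$ |
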